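\documentclass[12pt]{article}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{mydef}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\no}{\noindent}

\begin{document}
\title{Matching bounds for $p_c$ in bond percolation with an arbitrary neighbourhood}
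\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the order of $p_cV-1$ for bond percolation on a Cayley graph of degree $V$. Up to universal constants, it equals a quantity computed from the return probabilities of the random walk, unless nearly all the generators lie in a virtually cyclic subgroup. The bounds of Frei and Perkins and of Hong for range-$R$ percolation are special cases. For the upper bound we run an SIR epidemic against an arbitrary immune set, and we replace the block construction by a differential inequality for the probability that two epidemics fail to meet.
\end{abstract}

\section{Introduction}\label{s1}

\subsection{Bond percolation with a general neighbourhood and the main result}

Let $\Gamma$ be an infinite group with identity $o$, and let $\cN\subseteq\Gamma\setminus\{o\}$ be a finite symmetric set that generates $\Gamma$. We call $\cN$ the neighbourhood and put $V=|\cN|$. The Cayley graph $G$ has an edge between $x$ and $y$, written $x\sim y$, whenever $x^{-1}y\in\cN$. Declare each edge open with probability $p$, independently of the others. Write $x\lra y$ if an open path joins $x$ to $y$, and set
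\[
\cC_x=\{y:x\lra y\},\qquad p_c=\inf\{p:\P(|\cC_o|=\infty)>0\}.
\]
Comparison with a branching process gives $p_c\ge 1/(V-1)$. We ask how far $p_cV$ lies above $1$.

The most studied example is range-$R$ percolation, where $\Gamma=\Z^d$ with $d\ge2$ and $\cN=\{x:0<\|x\|_\infty\le R\}$. Penrose \cite{Pen93} proved that $p_cV\to1$ as $R\to\infty$. For $d>6$, van der Hofstad and Sakai \cite{HS05} found the correction, which has order $R^{-d}$. For $d=2,3$ the order is $R^{-(d-1)}$: the lower bound is due to Frei and Perkins \cite{FP16}, and the upper bound to Hong \cite{Hong21}, who adapted the methods of \cite{LPZ14}. Hong \cite{Hong23} also obtained lower bounds of order $R^{-4}\log R$ for $d=4$ and $R^{-d}$ for $d=5,6$. The upper bounds just cited rest on the lace expansion or on a block construction, and they use the Euclidean geometry of the lattice.

For other neighbourhoods and other groups, most results concern $p_cV$ itself. It tends to $1$ on the hypercubic lattice as $d\to\infty$ (Kesten \cite{Kes90}), and when $\cN$ is a large ball in a group of superlinear polynomial growth (Spanos and Tointon \cite{ST24}). Easo and Hutchcroft \cite{EH23} observed that $p_cV$ need not tend to $1$ with the degree. They conjectured that it is bounded on transitive graphs of superlinear growth, and this was recently proved by Hartarsky, Severo and Teixeira \cite{HST26}.

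In this paper we show that a single formula gives the order of $p_cV-1$, whatever the group and the shape of the neighbourhood. Let $P(x,y)=V^{-1}1(x\sim y)$ be the transition matrix of simple random walk, and write $P^n(A,B)=\sum_{x\in A,y\in B}P^n(x,y)$. Define
\begin{equation}\label{e:def}
q_n=\sup_{x,y}P^n(x,y),\qquad \Delta(T)=\sum_{n=1}^T nq_n,\qquad T_*=\min\{T\ge1: T\Delta(T)\ge1\}.
\end{equation}
For even $n$, $q_n$ is the return probability $P^n(o,o)$. Since $q_1=1/V$ and $q_n$ is nonincreasing,
\begin{equation}\label{e:facts}
V^{1/3}\le T_*\le V,\qquad T^2q_T\le2\Delta(T),\qquad \Delta(2T)\le4\Delta(T).
\end{equation}
These quantities have a simple meaning for the associated epidemic. An infection is lost when it falls on a site already used by a relative, and $\Delta(T)$ measures the loss due to relatives within genealogical distance $T$. An excess $pV-1=1/T$ takes about $T$ generations to be felt. The two effects balance at $T=T_*$.

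\medskip
\no\textbf{Convention on constants.} The letters $c,C$ denote positive constants that may change between occurrences. They are universal, except that they may depend on the numbers $b,\phi$ in \eqref{e:iso} where that hypothesis is used, and on $d$ or $\alpha$ in Corollary \ref{c:ex}. We write $f\asymp g$ for $cg\le f\le Cg$. Finite groups count as virtually cyclic.

\begin{theorem}\label{t:main}
There are universal constants $c,C>0$ such that the following hold for every $\Gamma$ and $\cN$.
\begin{enumerate}
\item[(i)] $p_cV-1\ge c/T_*$.
\item[(ii)] If $|\cN\setminus H|\ge CV/T_*$ for every virtually cyclic subgroup $H$ of $\Gamma$, then
\[
p_cV-1\le C/T_*.
\]
\end{enumerate}
\end{theorem}

By \eqref{e:facts}, the hypothesis of (ii) holds as soon as every virtually cyclic subgroup misses $CV^{2/3}$ generators. For all such graphs $p_cV-1\asymp1/T_*$, and in particular $p_cV\le1+CV^{-1/3}$. Here are two examples.

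\begin{corollary}\label{c:ex}
The following hold for all large $R$.
\begin{enumerate}
\item[(a)] For range-$R$ percolation on $\Z^d$,
\[
p_cV-1\asymp\begin{cases}R^{-(d-1)},&d=2,3,\\ R^{-4}\log R,&d=4,\\ R^{-d},&d\ge5.\end{cases}
\]
\item[(b)] Fix $3/5<\alpha\le1$. On $\Z^2$, let $\cN$ consist of the points $(j,0)$ with $1\le|j|\le R$ and the points $(0,j)$ with $1\le|j|\le R^\alpha$. Then $p_cV-1\asymp R^{-(3\alpha-1)/2}$.
\end{enumerate}
\end{corollary}

\begin{remark}
Some hypothesis is needed in (ii), and it is not enough to exclude one-dimensional groups. Take $\Gamma=\Z^2\times\Z_m$, with $\cN$ made of the nonzero elements of $\Z_m$ and the four unit vectors of $\Z^2$. Let $pV=1+\eps$ with $\eps$ small and fixed, and let $m$ be large. A cluster inside one copy of $\Z_m$ has mean size $O(\eps^2m)$, so on average it sends $O(\eps^2)$ open edges to other copies, and there is no percolation. Thus $p_cV$ stays away from $1$ although $T_*\to\infty$; compare \cite[Section 7]{EH23}. We do not determine the order of $p_cV-1$ when the hypothesis of (ii) fails, and we do not identify limiting constants.
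\end{remark}

The upper bound comes from a criterion that needs no symmetry. The definitions \eqref{e:def} make sense on any regular graph.

\begin{theorem}\label{t:crit}
For any $b\in(0,1]$ and $\phi>0$ there is $\eta>0$ with the following property. Let $G$ be an infinite connected $V$-regular simple graph, and let $T\ge1/\eta$ be an integer with $T\Delta(T)\le\eta$. Suppose that
\begin{equation}\label{e:iso}
P^T(W,W^c)\ge\phi T^3\big(|W|/T^3\big)^b\quad\text{for every finite set $W$ with }|W|\ge T^3.
\end{equation}
Then at $p=(1+2/T)/V$, every vertex $z$ satisfies $\P(|\cC_z|=\infty)\ge1/(4T)$.
\end{theorem}

\subsection{SIR epidemic with an immune set}\label{s1.2}

In this subsection and in Sections \ref{s3}--\ref{s6}, $G$ is an infinite connected $V$-regular simple graph, and we assume
\begin{equation}\label{e:stand}
\eta\le10^{-3},\qquad T\ge1/\eta,\qquad T\Delta(T)\le\eta.
\end{equation}
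Put $\eps=1/T$ and $a=5\eps$. We use the parametrization
\[
p=1-e^{-\beta/V},\qquad \beta\in[1+\eps,1+2\eps].
\]
Since $1/V\le\Delta(T)\le\eta\eps$, the mean $\mu=pV$ satisfies $1+0.99\eps\le\mu\le\beta$.

Let $\Lambda$ be a finite set of vertices and let $z\in\Lambda$. Start an SIR epidemic with $z$ infected, the rest of $\Lambda$ susceptible and $\Lambda^c$ immune. Each infected site infects each susceptible neighbour with probability $p$ and then recovers. The set of sites ever infected is the open cluster of $z$ in $\Lambda$. We denote it by $K_z$ or $K$, and we write $\P^\Lambda_\beta$ for the law of percolation on $\Lambda$.

We regard the epidemic as successful if it grows large or has many contacts with the immune set. For $1\le m\le n$, define
\begin{align}
\Theta_\beta(n)&=\inf_{\Lambda,z}\ T\,\E^\Lambda_\beta\Big[1-e^{-aP(K,\Lambda^c)}1(|K|<nT^2)\Big],\\
\Pi_\beta(m,n)&=\sup_{\Lambda,z}\ T\,\E^\Lambda_\beta\Big[e^{-aP(K,\Lambda^c)};\ mT^2\le|K|<nT^2\Big].
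\end{align}
The normalization reflects the fact that a nearly critical epidemic reaches size $T^2$ with probability of order $1/T$. Allowing every $\Lambda$ is what lets us restart the epidemic after any part of the graph has been explored. For $m\le n\le n'$, clearly
\begin{equation}\label{e:chain}
\Theta_\beta(n')\ge\Theta_\beta(n)-\Pi_\beta(n,n'),\qquad \Pi_\beta(m,n')\le\Pi_\beta(m,n)+\Pi_\beta(n,n').
\end{equation}

Theorem \ref{t:crit} will follow from two propositions. The first starts an induction on scales and the second continues it.

\begin{proposition}\label{p:first}
Let $n\ge1$ and $\kappa>0$. If $\eta$ is small enough, depending only on $n$ and $\kappa$, then for all $\beta\in[1+\eps,1+2\eps]$ and $1\le m\le n$,
\[
\Theta_\beta(m)\ge1/2,\qquad \Pi_\beta(m,n)\le Ce^{-m/3}+\kappa.
\]
\end{proposition}

\begin{proposition}\label{p:step}
There are a universal $\eta_1>0$ and a number $L_0=L_0(b,\phi)$ such that the following holds when $\eta\le\eta_1$ and \eqref{e:iso} is satisfied. Let $L_0\le L\le m\le n\le n'\le\exp(L^{1/3})$, and let $\beta\ge1+\eps$ and $\beta+20\eps L^{-1/2}\le\beta'\le1+2\eps$. If $\Theta_\beta(n)\ge1/4$ and $\Pi_\beta(m,n)\le e^{-L}$, then
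\[
\Pi_{\beta'}(n,n')\le C\exp\Big(-\frac{c\,n^{1+b}}{mL^3n'}\Big).
\]
\end{proposition}

Proposition \ref{p:step} is the main step. We grow one epidemic from a large set and another from the immune set, condition them not to meet, and show that they must then have a large common boundary. A small increase of $\beta$ therefore joins them. The resulting differential inequality is modelled on the surface tension bound of Lebowitz and Pfister \cite{LP81} for the Ising model.

The proof uses several known ideas. Looking for sites that are likely to be connected to both sides is the mid-point argument of \cite{EST25,DERST26}. The passage from fixed sets to clusters in Section \ref{s6.3} follows \cite{Hut23} and \cite[Section 2]{DERST26}. Lemma \ref{l:super} is in the spirit of the reversed Simon--Lieb inequality of \cite{DP24}, and the martingales of Section \ref{s3.2} go back to \cite{AKN87}. The task here is to obtain estimates that lose no power of $T$ or $V$.

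\subsection{Random walk on Cayley graphs}

The group structure enters only through the next two results, in which \eqref{e:stand} is not assumed.

\begin{proposition}\label{p:iso}
Let $G$ be a Cayley graph, and let $T$ be even with $q_T\le T^{-3}/2$. If $|\cN\setminus H|\ge2V/T$ for every virtually cyclic subgroup $H$, then \eqref{e:iso} holds with $b=1/5$ and $\phi=1/400$.
\end{proposition}

\begin{proposition}\label{p:lower}
There is a universal $\eta_0\in(0,1)$ such that on every Cayley graph, $p_cV-1\ge\Delta(T)/100$ for all $T\ge2$ with $T\Delta(T)\le\eta_0$.
\end{proposition}

\no\textbf{Organization of the paper.} Section \ref{s2} deduces the main results from the four propositions. Section \ref{s3} collects estimates for the epidemic, and Section \ref{s4} proves Proposition \ref{p:first}. Section \ref{s5} gives a regularity estimate, which is used in Section \ref{s6} to prove Proposition \ref{p:step}. Proposition \ref{p:lower} is proved in Section \ref{s7} and Proposition \ref{p:iso} in Appendix \ref{sA}. We use the Harris--FKG and BK inequalities \cite[Chapter 2]{Gri99} without further comment.

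\section{Induction on scales and proofs of the main results}\label{s2}

\subsection{Survival of the epidemic}

\begin{proof}[Proof of Theorem \ref{t:crit}]
Let $n_0$ be a large number depending only on $b$ and $\phi$, and set $n_{j+1}=n_j^{1+b/2}$. Fix $k$ with $(1+b/2)^{-k}\le b/8$, so that $n_{j-k}\le n_j^{b/8}$. Put $\beta_j=1+\eps$ for $j<k$. For $j\ge k$ put
\[
L_j=n_{j-k}^{b/16},\qquad \beta_j=\beta_{j-1}+20\eps L_j^{-1/2}.
\]
Each $L_j$ is the same fixed power of $n_{j+1}$. Hence, for large $n_0$, we have $L_j\ge L_0$, $n_{j+1}\le\exp(L_j^{1/3})$ and $\beta_j\le1+2\eps$ for all $j\ge k$, and also $\sum_j\exp(-n_j^{b/8})\le1/4$. We claim that for every $j\ge0$,
\begin{equation}\label{e:ind}
\Pi_\beta(n_j,n_{j+1})\le\exp(-n_j^{b/8})\quad\text{for all }\beta\in[\beta_j,1+2\eps].
\end{equation}
Choose $\eta\le\eta_1$ as in Proposition \ref{p:first}, with $n=n_k$ and $\kappa=\frac12\exp(-n_k^{b/8})$. This gives \eqref{e:ind} for $j<k$, and $\Theta_\beta(n_0)\ge1/2$ for all $\beta$.

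Let $j\ge k$ and assume \eqref{e:ind} for smaller indices. By \eqref{e:chain}, at $\beta=\beta_{j-1}$ we have
\[
\Theta_\beta(n_j)\ge1/4,\qquad \Pi_\beta(n_{j-k},n_j)\le k\exp(-n_{j-k}^{b/8})\le e^{-L_j}.
\]
Apply Proposition \ref{p:step} with $(L,m,n,n')=(L_j,n_{j-k},n_j,n_{j+1})$. Since $mL^3\le m^2\le n_j^{b/4}$, we have $n^{1+b}/(mL^3n')\ge n_j^{b/4}$. For large $n_0$ this proves \eqref{e:ind} for $j$.

It follows that $\Theta_{1+2\eps}(n_j)\ge1/4$ for all $j$. Take $\Lambda$ to be a ball around $z$ so large that $P(K,\Lambda^c)=0$ whenever $|K|<n_jT^2$. Then $\P(|\cC_z|\ge n_jT^2)\ge\eps/4$ at $\beta=1+2\eps$. Let $j\to\infty$ and note that $p\le(1+2\eps)/V$.
\end{proof}

\subsection{Proofs of Theorem \ref{t:main} and Corollary \ref{c:ex}}

\begin{proof}[Proof of Theorem \ref{t:main}]
(i) If $2\Delta(2)>\eta_0$, then $V<6/\eta_0$ and the bound follows from $p_c\ge1/(V-1)$. Otherwise let $T\ge2$ be maximal with $T\Delta(T)\le\eta_0$. Then $T\le T_*$, and $8T\Delta(T)\ge2T\Delta(2T)>\eta_0$ by \eqref{e:facts}. Proposition \ref{p:lower} gives $p_cV-1\ge\eta_0/(800T_*)$.

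(ii) Let $\eta\le10^{-3}$ be given by Theorem \ref{t:crit} for $b=1/5$ and $\phi=1/400$. If $T_*\le8/\eta^2$, then $V\le T_*^3$ is bounded and $p_cV-1\le V\le C/T_*$. Otherwise put $T=2\lfloor\eta T_*/4\rfloor$. Then
\[
1/\eta\le\eta T_*/4\le T\le\eta(T_*-1),
\]
so $T\Delta(T)\le\eta(T_*-1)\Delta(T_*-1)<\eta$, and $q_T\le T^{-3}/2$ by \eqref{e:facts}. If $C\ge8/\eta$, the hypothesis of (ii) allows us to apply Proposition \ref{p:iso}. Theorem \ref{t:crit} now gives $p_cV-1\le2/T\le8/(\eta T_*)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ex}]
For the range-$R$ walk in any dimension $d\ge1$, we have $q_n\asymp R^{-d}n^{-d/2}$ uniformly in $n$ and in large $R$. The upper bound is \cite[Proposition 3.2]{Hong21}, and the lower bound follows from Chebyshev's inequality. Every virtually cyclic subgroup of $\Z^d$ lies in a line through the origin.

(a) A line contains at most $2R$ generators, so Theorem \ref{t:main} applies. For $T\ge2$, the quantity $R^d\Delta(T)$ has order $T$, $\sqrt T$, $\log T$ and $1$ when $d=2$, $d=3$, $d=4$ and $d\ge5$ respectively. The corresponding orders of $T_*$ are $R$, $R^2$, $R^4/\log R$ and $R^d$.

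(b) Let $\rho\asymp R^{\alpha-1}$ be the proportion of vertical generators. The number $k$ of vertical steps among the first $n$ is binomial, and Cauchy--Schwarz gives $\E[(k(n-k))^{-1/2};0<k<n]\le C/(n\sqrt\rho)$. Conditioning on $k$, we obtain
\[
\frac{c(1-\rho)^n}{R\sqrt n}\le q_n\le C\Big(\frac{(1-\rho)^n}{R\sqrt n}+\frac{\rho^n}{R^\alpha}+\frac1{R^{1+\alpha}n\sqrt\rho}\Big).
\]
Hence $\Delta(T)\asymp\rho^{-3/2}/R$ for $1/\rho\le T\le CR\rho^{3/2}$. Since $\alpha>3/5$, we have $R\rho^{5/2}\to\infty$, and so $T_*\asymp R\rho^{3/2}$ and $\rho T_*\to\infty$. Every line misses at least $\rho V$ generators, so Theorem \ref{t:main} applies.
\end{proof}

\section{Preliminaries for the epidemic}\label{s3}

\subsection{Branching bounds}

Given $f:\Lambda\to[0,\infty)$, mark each $y\in\Lambda$ independently with probability $1-e^{-f(y)}$. Say that $z$ is \emph{detected} if $K_z$ contains a mark. This has probability $\E^\Lambda_\beta[1-e^{-f(K_z)}]$, where $f(K)=\sum_{y\in K}f(y)$.

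\begin{lemma}\label{l:gw}
(i) If $f(y)\le aP(y,\Lambda^c)+\eps^2$ for all $y$, then every site is detected with probability at most $a$. In particular $\P^\Lambda_\beta(|K|\ge T^2)\le8\eps$.

(ii) The probability that an open self-avoiding path of length $T$ starts at a given site is at most $15\eps$.
\end{lemma}

\begin{proof}
(i) Let $v(z)$ be the detection probability. The site $z$ is undetected exactly when it is unmarked and no open edge joins it to a site that is detected in $\Lambda\setminus\{z\}$. Using FKG and $1-pv\ge(1-p)^v$, we get
\[
-\log(1-v(z))\le f(z)+\beta\sum_{y\in\Lambda}P(z,y)v(y).
\]
Suppose that $v^*=\max v$ exceeds $a$. At a maximizing site we find $v^*+(v^*)^2/2\le\eps^2+(1+2\eps)v^*$, which is false for $v^*>5\eps$. For the last assertion take $f=\eps^2$.

(ii) Let $r_n$ be the supremum over sites of this probability for length $n$. In the same way, $r_{n+1}\le1-e^{-\beta r_n}\le\beta r_n/(1+\beta r_n/2)$. Thus $1/r_{n+1}\ge1/(\beta r_n)+1/2$, and $1/r_T\ge T\beta^{-T}/2\ge T/15$.
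\end{proof}

The next estimate concerns the subcritical value $p_0=(1-\eps)/V$, and it holds for any $T\ge2$. Let
\begin{equation}\label{e:green}
g=\sum_{k\ge0}(1-\eps)^kP^k,\qquad\text{so that}\quad\sum_yg(x,y)=T.
\end{equation}
Counting paths gives $\P_{p_0}(x\lra y)\le g(x,y)$. The tree-graph inequality of \cite{AN84} gives
\begin{equation}\label{e:tree}
\P_{p_0}(x\lra y,\ x\lra z)\le\sum_wg(x,w)g(w,y)g(w,z).
\end{equation}
Consequently, for the cluster $K$ of any site in any subset of $G$,
\begin{equation}\label{e:sub}
\E_{p_0}[P(K,K)]\le T\sum_{n\ge1}n(1-\eps)^{n-1}q_n\le T\big(\Delta(T)+T^2q_T\big)\le3T\Delta(T).
\end{equation}

\subsection{Exploration and exponential moments}\label{s3.2}

We reveal $K=K_z$ one edge at a time. Keep a queue of infected sites, initially $\{z\}$. Remove the first site $x$ from the queue, and test in a fixed order each edge from $x$ to a site of $\Lambda$ not yet infected. When the edge is open, append its endpoint to the queue. No edge is tested twice, so each test succeeds with probability $p$ given the past.

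There are $|K|-1$ successes. Write the number of tests as $V(|K|-D)$, so that $VD$ counts the ordered pairs $x\sim y$ with $x\in K$ that are never tested. An edge inside $K$ gives two ordered pairs, at most one of which is tested. Therefore
\begin{equation}\label{e:def-D}
D=P(K,\Lambda^c)+J,\qquad \tfrac12P(K,K)\le J\le P(K,K).
\end{equation}
For real $\lambda$, the exponential supermartingale of the tests gives
\[
\E^\Lambda_\beta\exp\big(\lambda(|K|-1)-\mu(e^\lambda-1)(|K|-D)\big)\le1.
\]
Take $\lambda=\pm\eps$ and use $1+0.99\eps\le\mu\le1+2\eps$. We find that
\begin{equation}\label{e:mart}
M_+=e^{\eps D-3\eps^2|K|}\ \text{ and }\ M_-=e^{\eps^2|K|/3-2\eps D}\quad\text{satisfy}\quad\E^\Lambda_\beta M_\pm\le e^{\pm\eps}.
\end{equation}

\begin{lemma}\label{l:tail}
For $\lambda\ge1$, the event $E_\lambda=\{\eps D\ge6\eps^2|K|+\lambda\}$ satisfies
\[
\E^\Lambda_\beta[D;E_\lambda]\le Ce^{-\lambda/2},\qquad\P^\Lambda_\beta(E_\lambda)\le C\eps e^{-\lambda/2}.
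\]
\end{lemma}

\begin{proof}
By \eqref{e:mart} and Lemma \ref{l:gw}(i),
\[
\E(M_+-1)^+\le e^\eps-1+\E[1-e^{-3\eps^2|K|}]\le17\eps.
\]
On $E_\lambda$ we have $M_+\ge e^{\lambda/2+\eps D/2}$, and so $M_+-1\ge e^{\lambda/2}\eps D/2$. This proves the first bound. The second follows because $D\ge T$ on $E_\lambda$.
\end{proof}

\begin{mydef}
A finite set $A$ is \emph{sparse} if $P(A,Z)\le|A|/2+201\eps|Z|$ for every finite set $Z$.
\end{mydef}

\begin{lemma}\label{l:sparse}
For $n\ge1$ we have $\P^\Lambda_\beta(|K|\ge nT^2,\ K\text{ is not sparse})\le C\eps e^{-n/2}$.
\end{lemma}

\begin{proof}
Call a test aimed at $y$ \emph{late} if at least $200\eps V$ earlier tests were aimed at $y$. Let $N$ be the number of late tests and $N'$ the number of these that succeed. Each site receives at most $201\eps V$ tests that are not late, so
\[
P(K,Z)\le D+N/V+201\eps|Z|.
\]
A successful late test adds a site $y$ with $P(y,K)\ge200\eps$. Hence $N'\le P(K,K)/(200\eps)\le D/(100\eps)$.

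Suppose that $|K|\ge nT^2$, that $K$ is not sparse, and that $E_n$ fails. Then $D\le7\eps|K|$, which gives $N'\le0.07|K|$ and $N/V\ge0.4|K|$. Thus $(1-e^{-1})pN-N'\ge0.18nT^2$. Whether a test is late is known before it is made, so $\E\exp((1-e^{-1})pN-N')\le1$. The event just described therefore has probability at most $e^{-0.18nT^2}\le\eps e^{-n}$. Lemma \ref{l:tail} completes the proof.
\end{proof}

\section{Mass propagation at the first scale}\label{s4}

\begin{proof}[Proof of Proposition \ref{p:first}]
We first show that
\[
\iota:=\sup_{\Lambda,z,\beta}\E^\Lambda_\beta[J;\ |K|<nT^2]
\]
is small when $\eta$ is small. Compare the law of the sequence of tests with its law at $p_0=(1-\eps)/V$. For a sequence with $s=|K|-1$ successes and $f=V(|K|-D)-s$ failures, the likelihood ratio is
\[
\Big(\frac p{p_0}\Big)^s\Big(\frac{1-p}{1-p_0}\Big)^f\le\exp\Big((\mu-1+\eps)\Big(\frac s{1-\eps}-\frac fV\Big)\Big)\le\exp\big(3\eps(2\eps|K|+D)\big).
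\]
On $\{|K|<nT^2\}\setminus E_\lambda$ this is at most $e^{24n+3\lambda}$. By \eqref{e:sub}, \eqref{e:def-D} and Lemma \ref{l:tail},
\[
\iota\le3\eta e^{24n+3\lambda}+Ce^{-\lambda/2}.
\]
Choosing first $\lambda$ and then $\eta$, we may assume that $\iota\le\min(\kappa/2,1/10)$.

By \eqref{e:def-D} we have
\begin{equation}\label{e:compare}
e^{-aP(K,\Lambda^c)}\le e^{-2\eps P(K,\Lambda^c)}\le e^{-2\eps D}+2\eps J.
\end{equation}
Since $e^{-2\eps D}\le M_-$, it follows from \eqref{e:mart} that $\Theta_\beta(m)\ge T(1-e^{-\eps})-2\iota\ge1/2$.

For the second assertion, use \eqref{e:mart}, \eqref{e:compare} and Lemma \ref{l:gw}(i) to get
\begin{align*}
\E[M_-;|K|\ge T^2]&\le1-\E[e^{-2\eps D};|K|<T^2]\\
&\le\P(|K|\ge T^2)+\E[1-e^{-2\eps P(K,\Lambda^c)}]+2\eps\iota\le C\eps.
\end{align*}
On $\{|K|\ge mT^2\}$ we have $e^{-2\eps D}\le e^{-m/3}M_-$. Another use of \eqref{e:compare} gives $\Pi_\beta(m,n)\le Ce^{-m/3}+2\iota$.
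\end{proof}

\section{Regularity of the detection probability}\label{s5}

Let $\Lambda$ be finite, and split $\Lambda^c$ into a finite set $X$ and its complement $Y$. Fix $0\le h\le\eps^2$ and mark the sites of $\Lambda$ with intensity $f(y)=aP(y,Y)+h$. Define
\begin{equation}\label{e:v}
v(x)=\begin{cases}\E^\Lambda_\beta[1-e^{-f(K_x)}],&x\in\Lambda,\\ a,&x\in Y,\\ 0,&x\in X.\end{cases}
\end{equation}
By Lemma \ref{l:gw}, $0\le v\le a$. We show that $v$ is nearly superharmonic away from $X$. Put $w_k=\sum_{l=\max(k,1)}^Tq_l$ for $0\le k\le T$, so that $\sum_kw_k\le2\Delta(T)\le2\eta\eps$.

\begin{lemma}\label{l:super}
There is a universal $C_1\ge1$ such that, at every vertex,
\[
Pv-v\le C_1\eps(v+Pv)+C_1\sum_{k=0}^Tw_kP^kv+1_X\,Pv.
\]
\end{lemma}

\begin{proof}
This is clear on $X$ and on $Y$. Let $x\in\Lambda$, and put
\[
\psi=f(x)+\beta\sum_{y\in\Lambda\setminus\{x\}}P(x,y)1(y\text{ is detected in }\Lambda\setminus\{x\}).
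\]
Given the edges and marks in $\Lambda\setminus\{x\}$, the site $x$ is detected with probability $1-e^{-\psi}$, and $1-e^{-\psi}\ge\psi-\psi(1-e^{-\psi})$. Hence $v(x)\ge\E\psi-\E[\psi;x\text{ is detected}]$.

Let $\pi(x,y)$ be the probability that both $x$ and $y$ are detected. If $y$ is detected in $\Lambda$ but not in $\Lambda\setminus\{x\}$, then $x$ is detected. Also $f(x)+\beta\sum_{y\in\Lambda}P(x,y)v(y)\ge Pv(x)$ and $f(x)\le6\eps$. Therefore
\begin{equation}\label{e:super1}
Pv(x)-v(x)\le6\eps v(x)+2\beta\sum_{y\in\Lambda}P(x,y)\pi(x,y).
\end{equation}

To bound $\pi(x,y)$, choose open self-avoiding paths from $x$ and from $y$ to marks. If they have no common vertex, the two detections occur disjointly. Otherwise let $w$ be the first vertex of the second path that lies on the first. We obtain edge-disjoint open paths from $x$ to $w$, from $y$ to $w$, and from $w$ to a mark. If the path from $y$ to $w$ has length at least $T$, then the event of Lemma \ref{l:gw}(ii) at $y$ occurs disjointly from the detection of $x$. The same holds with $x$ and $y$ exchanged. In the remaining case both paths have length less than $T$. By BK and $\mu^{2T}\le e^4$,
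\[
\pi(x,y)\le20\eps v(x)+15\eps v(y)+e^4\sum_w\sum_{0\le i,j<T}P^i(x,w)P^j(y,w)v(w).
\]
Averaging over $y$ replaces $P^j(y,w)$ by $P^{j+1}(x,w)$. In the product $P^i(x,w)P^{j+1}(x,w)$, bound the factor with the larger exponent $l$ by $q_l$. The triple sum is then at most $2\sum_kw_kP^kv(x)$. Substitute this in \eqref{e:super1}.
\end{proof}

The next lemma compares the boundary of a set for the $T$-step walk with sums that involve only one step.

\begin{lemma}\label{l:onestep}
There is a universal $\eta_1>0$ such that the following holds for $\eta\le\eta_1$. If $Z$ is finite and $v\ge\eps/10$ on $Z^c$, then
\[
P^T(Z,Z^c)\le CT\Big(\sum_{x\in Z}Pv(x)+T\sum_{x\in X}Pv(x)\Big).
\]
\end{lemma}

\begin{proof}
Let $\sigma_j=\sum_{x\in Z}P^jv(x)$, so that $P^j(Z,Z^c)\le10T\sigma_j$. Since $P$ is symmetric and $v\le a$,
\begin{equation}\label{e:subadd}
\sigma_{i+j}=\sum_xP^i(x,Z)P^jv(x)\le\sigma_j+aP^i(Z,Z^c)\le\sigma_j+50\sigma_i.
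\end{equation}
Put $T'=\lfloor T/(8C_1)\rfloor$, which is at least $1$ if $\eta_1$ is small, and let $\sigma^*=\max_{1\le j\le T'}\sigma_j$. By \eqref{e:subadd}, $\sigma_j\le C_2\sigma^*$ for $1\le j\le2T$, where $C_2$ is universal.

Multiply the inequality of Lemma \ref{l:super} by $P^j(x,Z)\le1$ and sum over $x$. For $1\le j<T'$ this gives
\[
\sigma_{j+1}-\sigma_j\le2C_1\eps\sigma^*+2C_1C_2\eta\eps\sigma^*+\sum_{x\in X}Pv(x).
\]
Summing over $j$, we get $\sigma^*\le\sigma_1+(1/4+2C_1C_2\eta)\sigma^*+T\sum_{x\in X}Pv(x)$. If $\eta_1\le1/(8C_1C_2)$, the middle term can be absorbed on the left. Finally $P^T(Z,Z^c)\le10TC_2\sigma^*$.
\end{proof}

\section{Mass propagation at larger scales}\label{s6}

In this section we assume the hypotheses of Proposition \ref{p:step}, and we take $L_0$ large whenever necessary. Set
\[
\gamma=L^{-1/2},\qquad\delta=a\gamma,\qquad h=\frac L{nT^2}\le\eps^2.
\]

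\subsection{Two competing epidemics}

Fix a finite set $\Lambda_0$ and a sparse set $A\subseteq\Lambda_0$ with $nT^2\le|A|<n'T^2$. Put $B=\Lambda_0^c$ and $U=\Lambda_0\setminus A$. Form a weighted graph on $U$ and two extra vertices $\sA,\sB$ by setting, for $x,y\in U$,
\[
\mathsf w(x,y)=P(x,y),\quad\mathsf w(x,\sA)=P(x,A),\quad\mathsf w(x,\sB)=P(x,B)+h/a,\quad\mathsf w(\sA,\sB)=P(A,B).
\]
For sets, $\mathsf w(\cdot,\cdot)$ denotes the total weight between them. Let $\omega_0$ have law $\P^U_\beta$, and call its clusters \emph{pieces}. Independently, let $\omega_1$ contain each edge $e$ of the weighted graph with probability $1-e^{-t\mathsf w(e)}$. Let $\cX$ and $\cY$ be the clusters of $\sA$ and $\sB$ in $\omega_0\cup\omega_1$, and define
\[
\cS=\{\cX\ne\cY\},\qquad F(t)=-\log\P(\cS).
\]
We write $\Q$ for expectation conditional on $\cS$. On $\cS$, put
\[
X=A\cup(\cX\cap U),\qquad Y=B\cup(\cY\cap U),\qquad\Lambda=U\setminus(X\cup Y).
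\]
Russo's formula gives
\begin{equation}\label{e:russo}
F'(t)=\Q[I],\qquad\text{where } I=\mathsf w(\cX,\cY)=P(X,Y)+\frac ha|X\setminus A|.
\end{equation}
The values of $\cX$ and $\cY$ are determined by the edges that touch them. So, given $\cX$ and $\cY$, the configurations $\omega_0,\omega_1$ inside $\Lambda$ have their original laws. For a piece $K\subseteq\Lambda$, define
\[
\xi(K)=a\,\mathsf w(K,\cX)=aP(K,X),\qquad\zeta(K)=a\,\mathsf w(K,\cY)=aP(K,Y)+h|K|.
\]
All sums over $K$ and $K'$ below run over the pieces contained in $\Lambda$.

\begin{lemma}\label{l:switch}
For $t\ge\delta$, each of the following is at most $aF'(t)$:
\begin{gather}
\Q\Big[\sum_K(e^{\gamma\xi(K)}-1)\zeta(K)\Big],\qquad\Q\Big[\sum_K\xi(K)(e^{\gamma\zeta(K)}-1)\Big],\label{e:sw1}\\
\Q\Big[\sum_{K\ne K'}\xi(K)\big(1-e^{-\delta P(K,K')}\big)(e^{\gamma\zeta(K')}-1)\Big].\label{e:sw2}
\end{gather}
\end{lemma}

\begin{proof}
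Condition on $\omega_0$ throughout. Say that two sets are \emph{linked} if an edge of $\omega_1$ joins them. Fix a piece $K'$, and let $\cX',\cY'$ be the clusters of $\sA,\sB$ after $K'$ is deleted.

The event $\cS\cap\{K'\subseteq\Lambda\}$ says that $\cX'\ne\cY'$ and that $K'$ is linked to neither; in this case $(\cX,\cY)=(\cX',\cY')$. The event $\cS\cap\{K'\subseteq\cY\}$ says that $\cX'\ne\cY'$ and that $K'$ is linked to $\cY'$ but not to $\cX'$; in this case $\cX=\cX'$. Given the configuration off $K'$, the second event is $e^{t\mathsf w(K',\cY')}-1$ times as likely as the first. Hence
\[
\E\big[\mathsf w(K',\cX)(e^{t\mathsf w(K',\cY)}-1);\ \cS,\ K'\subseteq\Lambda\big]=\E\big[\mathsf w(K',\cX);\ \cS,\ K'\subseteq\cY\big].
\]
The sum of the right side over $K'$ is at most $\E[I;\cS]$. Since $t/a\ge\gamma$, this bounds the second expression in \eqref{e:sw1}. The first is symmetric.

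Now fix also a piece $K\ne K'$. Given $\cX,\cY$ with $K,K'\subseteq\Lambda$, the two pieces are linked with probability $1-e^{-tP(K,K')}$. So we may replace the middle factor in \eqref{e:sw2} by the indicator that they are linked, which only increases the expectation. The same comparison as above gives
\begin{align*}
&\E\big[\mathsf w(K,\cX)(e^{t\mathsf w(K',\cY)}-1);\ \cS,\ K,K'\subseteq\Lambda,\ K\text{ linked to }K'\big]\\
&\qquad=\E\big[\mathsf w(K,\cX);\ \cS,\ K,K'\subseteq\cY,\ K\text{ linked to }K',\ K\not\subseteq\cY'\big].
\end{align*}
For a given $K$, the event on the right holds for at most one $K'$. Indeed, suppose it holds for $K_1'$ and $K_2'$. A simple path of linked pieces from $\sB$ to $K$ passes through both, say through $K_1'$ first. Following this path to $K_1'$ and then stepping directly to $K$ avoids $K_2'$, a contradiction. The sum of the right side over $K$ and $K'$ is therefore at most $\E[I;\cS]$.
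\end{proof}

\subsection{A lower bound for the interface}

\begin{lemma}\label{l:key}
For $\delta\le t\le2\delta$ we have $F'(t)\ge cTn^b/(mL)$.
\end{lemma}

\begin{proof}
Condition on $\cX$ and $\cY$, and write $\E$ and $\P$ for the law $\P^\Lambda_\beta$ of the pieces in $\Lambda$. Put
\[
\alpha(K)=1-e^{-\xi(K)},\qquad\alpha'(K)=1-e^{-\zeta(K)},\qquad u(x)=\E\,\alpha(K_x).
\]
Let $v$ be as in \eqref{e:v}, so that $v(x)=\E\,\alpha'(K_x)$ on $\Lambda$. By Lemma \ref{l:gw}, $u\le a$.

\medskip
\no\textbf{Step 1: the two epidemics overlap.} We have $\xi(K)+\zeta(K)=aP(K,\Lambda^c)+h|K|$, and $h|K|\ge L$ when $|K|\ge nT^2$. Hence on $\Lambda$,
\[
u+v\ge(1-e^{-L})\Theta_\beta(n)\eps\ge\eps/5.
\]
Let $Z=X\cup\{x\in\Lambda:u(x)\ge\eps/10\}$. Then $v\ge\eps/10$ on $Z^c$.

If $|Z|\ge T|A|/804$, then $|Z|\ge nT^3/804\ge T^3$, and \eqref{e:iso} together with Lemma \ref{l:onestep} gives
\begin{equation}\label{e:overlap0}
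\sum_{x\in Z}Pv(x)+T\sum_{x\in X}Pv(x)\ge cT^2n^b.
\end{equation}
Otherwise $P(A,Z^c)\ge|A|/4$ because $A$ is sparse. Then $\sum_{x\in X}Pv(x)\ge\eps|A|/40$, and \eqref{e:overlap0} holds again. Since $1\le10Tu$ on $Z\setminus X$, we conclude that
\begin{equation}\label{e:overlap}
\sum_{x\in X}Pv(x)+\sum_{x\in\Lambda}u(x)Pv(x)\ge cTn^b.
\end{equation}

\no\textbf{Step 2: reduction to pairs of pieces.} The first sum in \eqref{e:overlap} equals
\[
aP(X,Y)+\E\sum_KP(K,X)\alpha'(K)\le aI+a^{-1}\E\sum_K\xi(K)\zeta(K).
\]
In the second sum, the neighbours in $Y$ contribute $a\E\sum_KP(K,Y)\alpha(K)\le\E\sum_K\xi(K)\zeta(K)$. By FKG, the neighbours in $\Lambda$ contribute at most
\[
W=\E\sum_{K,K'}P(K,K')\alpha(K)\alpha'(K'),
\]
where $K=K'$ is allowed. By \eqref{e:sw1},
\begin{equation}\label{e:xizeta}
\Q\Big[\sum_K\xi(K)\zeta(K)\Big]\le aF'/\gamma.
\end{equation}
Averaging \eqref{e:overlap} over $\cX$ and $\cY$, we obtain
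\begin{equation}\label{e:reduce}
cTn^b\le3F'/\gamma+\Q[W].
\end{equation}

It remains to bound $\Q[W]$. Call a piece $K'$ \emph{bad} if
\[
|K'|\ge mT^2,\qquad\xi(K')<L/4,\qquad\zeta(K')<L/4.
\]
Note that $\zeta(K')<L/4$ forces $|K'|<nT^2/4$. A bad piece also has $aP(K',\Lambda^c)<L/2$. Therefore
\begin{equation}\label{e:bad}
\P(K_z\text{ is bad})\le e^{L/2}\eps\,\Pi_\beta(m,n)\le\eps e^{-L/2}\quad\text{for all }z\in\Lambda.
\end{equation}
Put $\ell(K')=12\eps^2|K'|+2L$, and call the pair $(K,K')$ \emph{crowded} if $P(K,K')>T\ell(K')$. If $|K'|<nT^2/4$, then $\ell(K')\le5n$.

\medskip
\no\textbf{Step 3: crowded pairs, and pairs with $K'$ bad.} First let $K\ne K'$, and write the contribution to $W$ as a sum over $x,z\in\Lambda$ with weight $P(x,z)$, where $K=K_x$ and $K'=K_z$.

Given $K_z\not\ni x$, the piece $K_x$ is a cluster in $\Lambda\setminus K_z$, so the conditional mean of $\alpha(K_x)$ is at most $u(x)$. By \eqref{e:bad}, the pairs with $K'$ bad contribute at most $\eps e^{-L/2}\sum_xu(x)$.

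Given $K_x\not\ni z$, the piece $K_z$ is a cluster in $\Lambda\setminus K_x$. Its exploration there has $D\ge P(K_z,K_x)$ by \eqref{e:def-D}. So a crowded pair implies $E_L$, and by Lemma \ref{l:tail} the crowded pairs contribute at most $C\eps e^{-L/2}\sum_xu(x)$.

Now let $K=K'$. Since $\alpha(K)\le a\sum_{z\in K}P(z,X)$, the contribution is at most
\[
a\sum_{z\in\Lambda}P(z,X)\,\E\big[P(K_z,K_z);\ (K_z,K_z)\text{ is crowded or }K_z\text{ is bad}\big].
\]
We have $P(K_z,K_z)\le2D$, and again a crowded pair implies $E_L$. A bad piece that is not crowded has $P(K_z,K_z)\le5nT$. By Lemma \ref{l:tail} and \eqref{e:bad}, the last expectation is at most $Cne^{-L/2}$.

Altogether, the pairs considered in this step contribute at most
\[
C\eps e^{-L/2}\Big(\sum_{x\in\Lambda}u(x)+n|X|\Big).
\]
Now $\sum_xu(x)=\E\sum_K|K|\alpha(K)\le h^{-1}\E\sum_K\xi(K)\zeta(K)$, and $|X|\le n'T^2+aI/h$ by \eqref{e:russo}. Also $a/h\le5nT$. Using \eqref{e:xizeta} and $n\le n'\le\exp(L^{1/3})$, we see that the contribution to $\Q[W]$ is at most
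\begin{equation}\label{e:step3}
Ce^{-L/2}nn'(F'/\gamma+T)\le e^{-L/4}(F'+T).
\end{equation}

\no\textbf{Step 4: the remaining pairs.} These are not crowded and $K'$ is not bad. There are two cases.

(a) Suppose that $|K'|<mT^2$ or $\zeta(K')\ge L/4$. We claim that
\begin{equation}\label{e:ell}
\ell(K')\alpha'(K')\le14m\gamma^{-1}(e^{\gamma\zeta(K')}-1).
\end{equation}
If $|K'|<mT^2$, this follows from $\ell(K')\le14m$ and $\alpha'\le\zeta$. If $\zeta(K')\ge L/4$, then $h|K'|\le\zeta(K')$ gives $\ell(K')\le20n\zeta(K')$. This is at most $e^{\gamma\zeta(K')}-1$, because $\gamma L/4=\sqrt L/4$ and $n\le\exp(L^{1/3})$.

For $K\ne K'$, the inequality $r\le(r+1/\delta)(1-e^{-\delta r})$ gives
\[
P(K,K')\le2T\gamma^{-1}\ell(K')\big(1-e^{-\delta P(K,K')}\big).
\]
For $K=K'$ we use $P(K,K')\le T\ell(K')$. By \eqref{e:ell}, \eqref{e:sw2} and the second bound in \eqref{e:sw1}, case (a) contributes at most $Cm\gamma^{-2}F'$ to $\Q[W]$.

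(b) Otherwise $\xi(K')\ge L/4>\zeta(K')$, and so $|K'|<nT^2/4$. The term with $K=K'$ is at most $5nT\zeta(K')$. For the terms with $K\ne K'$, drop the requirement that the pair is not crowded, and condition on $K'=K_z$ as in Step 3. Since $u\le a$, these terms contribute at most $\E\sum_{K'}a|K'|\zeta(K')$, summed over the pieces of type (b). Here $a|K'|\le2nT$. For such pieces $7n\le e^{\gamma\xi(K')}-1$, so case (b) contributes at most
\[
T\,\Q\Big[\sum_{K'}(e^{\gamma\xi(K')}-1)\zeta(K')\Big]\le5F'.
\]

Combining \eqref{e:reduce}, \eqref{e:step3} and Step 4, and recalling that $\gamma^{-2}=L$, we get $cTn^b\le CmLF'+e^{-L/4}T$. The last term can be absorbed when $L_0$ is large.
\end{proof}

\subsection{Proof of Proposition \ref{p:step}}\label{s6.3}

Integrating Lemma \ref{l:key} over $[\delta,2\delta]$ gives $F(2\delta)\ge cn^b/(mL^{3/2})$.

We first weaken the edges to $\sB$. Let $\cC$ be the union of $A$ and the sites of $U$ joined to $\sA$ without using $\sB$, at $t=2\delta$. Then
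\[
e^{-F(2\delta)}=\E\exp\big(-2\delta P(\cC,B)-2\gamma h|\cC\setminus A|\big).
\]
Put $\varrho=n/(Ln')\le1$ and $h'=2\gamma h\varrho\le1/(n'T^2)$. By Jensen's inequality,
\begin{equation}\label{e:set}
\E\exp\big(-2\delta P(\cC,B)-h'|\cC\setminus A|\big)\le e^{-\varrho F(2\delta)}\le e^{-L'},\qquad\text{where }L'=\frac{c\,n^{1+b}}{mL^3n'}.
\end{equation}
This holds for every finite $\Lambda_0$ and every sparse $A\subseteq\Lambda_0$ with $nT^2\le|A|<n'T^2$.

Now fix $\Lambda_0$ and $z\in\Lambda_0$. Let $\omega$ be percolation on $\Lambda_0$ with parameter $\beta+2\delta$. Let $\omega'$ be an independent percolation with parameter $\beta'-\beta-2\delta$, which is at least $2\delta$ since $4\delta=20\eps L^{-1/2}$. Let $K$ be the cluster of $z$ in $\omega\cup\omega'$, which has law $\P^{\Lambda_0}_{\beta'}$. Mark the sites $y\in\Lambda_0$ with intensity $2\delta P(y,B)+h'$, and let $\cI$ be the set of sites joined to a mark in $\omega$. We estimate
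\[
\Sigma=\E\big[e^{2\delta P(K,\cI)};\ K\text{ contains no mark},\ |K|\ge T^2\big]
\]
in two ways.

First condition on $\cI\not\ni z$, and let $K^0$ be the cluster of $z$ in the restriction of $\omega\cup\omega'$ to $\Lambda_0\setminus\cI$. The cluster $K$ contains no mark exactly when no edge of $\omega'$ joins $K^0$ to $\cI$, and in that case $K=K^0$. Given $\cI$ and $K^0$, this has probability at most $e^{-2\delta P(K^0,\cI)}$. Given $\cI$, the cluster $K^0$ has law $\P_{\beta'}^{\Lambda_0\setminus\cI}$. By Lemma \ref{l:gw}, $\Sigma\le8\eps$.

Next condition on $K=A$, where $A$ is sparse and $nT^2\le|A|<n'T^2$. The set $A$ contains no mark with probability at least $e^{-1-2\delta P(A,B)}$. Given this as well, $\cI$ is determined by $\omega$ and the marks on $U=\Lambda_0\setminus A$, which have their original laws. The left side of \eqref{e:set} is the probability that $\sA$ is not joined to $\sB$ when the edges from $U$ to $\sB$ are replaced by these marks. So it equals $e^{-2\delta P(A,B)}\E[e^{-2\delta P(A,\cI)}]$, with $\cI$ computed in $U$. Jensen's inequality gives
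\[
\E[e^{2\delta P(A,\cI)}]\ge e^{L'-2\delta P(A,B)}.
\]
Summing over $A$ and using $4\delta\le a$, we find that
\[
8\eps\ge\Sigma\ge e^{L'-1}\,\E\big[e^{-aP(K,B)};\ K\text{ is sparse},\ nT^2\le|K|<n'T^2\big].
\]
Together with Lemma \ref{l:sparse}, this yields $\Pi_{\beta'}(n,n')\le Ce^{-L'}+Ce^{-n/2}$. We may take $c\le1/2$ in the definition of $L'$, so that $L'\le n/2$, and the proposition follows. \qed

\section{The lower bound}\label{s7}

\begin{proof}[Proof of Proposition \ref{p:lower}]
Let $\eps=1/T$ and $\Delta=\Delta(T)$, and work at $p_0=(1-\eps)/V$ on the whole Cayley graph. Let $K=\cC_o$ and $\chi=\E|K|\le T$. Explore $K$ as in Section \ref{s3.2}; now $D=J$. Wald's identity gives $\chi-1=(1-\eps)(\chi-\E J)$, that is,
\begin{equation}\label{e:wald}
\eps\chi=1-(1-\eps)\E J.
\end{equation}
By \eqref{e:sub} and \eqref{e:def-D}, $\chi\ge T/2$ if $\eta_0\le1/6$. The mean-field bound of Aizenman and Newman \cite{AN84} states that $V(p_c-p_0)\ge1/\chi$. With \eqref{e:wald} and \eqref{e:def-D}, it gives
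\begin{equation}\label{e:low1}
p_cV-1\ge\frac\eps4\,\E[P(K,K)]=\frac\eps4\sum_yP(o,y)\,\E[|K|;\ o\lra y].
\end{equation}
The equality uses translation invariance.

Let $\pi=(x_1,\dots,x_n)$ be a self-avoiding path from $o$ to $y$, with $2\le n\le T$. Let $K^i$ be the cluster of $x_i$ after the edges of $\pi$ are removed, and let $\mathcal A$ be the event that $K^1,\dots,K^n$ are distinct. If $\pi$ is open and $\mathcal A$ occurs, then $\pi$ is the only open self-avoiding path from $o$ to $y$, and $|K|=\sum_i|K^i|$. Hence
\begin{equation}\label{e:low2}
\E[|K|;\ o\lra y]\ge\sum_\pi p_0^{n-1}\sum_{i=1}^n\E[|K^i|;\mathcal A].
\end{equation}
Recall $g$ from \eqref{e:green}, and let $g^2$ be its matrix square. A path from $x_i$ that uses an edge of $\pi$ visits some other $x_j$. So BK gives
\[
\E|K^i|\ge\chi-T\sum_{j\ne i}g(x_i,x_j).
\]
Suppose that $z\in K^i$ and $\mathcal A$ fails. Then either $x_i\lra z$ occurs disjointly from some connection $x_j\lra x_k$ with $j<k$, or $x_i$ is connected to $z$ and to some $x_j$ with $j\ne i$. By BK and \eqref{e:tree},
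\[
\E[|K^i|;\mathcal A^c]\le T\sum_{j<k}g(x_j,x_k)+T\sum_{j\ne i}g^2(x_i,x_j).
\]
Therefore
\[
\sum_i\E[|K^i|;\mathcal A]\ge T\Big(\frac n2-N(\pi)\Big),\qquad\text{where }N(\pi)=\sum_{i\ne j}(ng+g^2)(x_i,x_j).
\]
If a walk $\pi$ is not self-avoiding, then $N(\pi)\ge2n$. We may thus include all walks after substituting this bound in \eqref{e:low2}. The factor $P(o,y)$ in \eqref{e:low1} closes the walk, and $e^{-1}\le(1-\eps)^{n-1}\le1$. We obtain
\begin{equation}\label{e:low3}
p_cV-1\ge\frac14\Big(\frac16\sum_{n=2}^TnP^n(o,o)-\mathcal E\Big),
\end{equation}
where $\mathcal E$ is the sum of $V^{-n}N(\pi)$ over the closed walks from $o$ of length $2\le n\le T$.

Since $q_1=P^2(o,o)$ and $q_{2k+1}\le q_{2k}=P^{2k}(o,o)$, the sum in \eqref{e:low3} is at least $\Delta/3$. Rotating and translating the closed walks gives
\[
\mathcal E=\sum_{\substack{i,j\ge1\\ i+j\le T}}\ \sum_{k\ge0}(i+j)(i+j+k+1)(1-\eps)^k\sum_xP^i(o,x)P^j(o,x)P^k(o,x).
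\]
Order the numbers $i,j,k$ as $l_1\le l_2\le l_3$. Then $1\le l_2\le T$, the sum over $x$ is at most $q_{l_3}q_{l_1+l_2}\le q_{l_3}q_{l_2}$, and the polynomial factor is at most $8l_3^2$. If $l_3>T$, then $l_3=k$. Hence
\[
\mathcal E\le C\sum_{l=1}^T(l+1)q_l\,\Big(\sum_{l=1}^Tl^2q_l+q_T\sum_{l>T}l^2(1-\eps)^l\Big)\le C\Delta\cdot T\Delta\le C\eta_0\Delta.
\]
For small $\eta_0$, the right side of \eqref{e:low3} is at least $\Delta/100$.
\end{proof}

\appendix

\section{Isoperimetry for the $T$-step walk}\label{sA}

This appendix proves Proposition \ref{p:iso}. Write $\nu(x)=P^T(o,x)$.

\begin{lemma}\label{l:escape}
Under the hypotheses of Proposition \ref{p:iso}, $\nu(H)\le7/8$ for every virtually cyclic subgroup $H$.
\end{lemma}

\begin{proof}
The walk induces a Markov chain on the right cosets of $H$, with a symmetric transition matrix $\bar P$. Let $\rho=1-\bar P^2(H,H)$. Since $\bar P^2(H,H)=\sum_{Hx}\bar P(H,Hx)^2$, some coset $Hx$ contains at least $(1-\rho)V$ generators. The symmetric set $\cN'=\cN\cap Hx\cap x^{-1}H$ then has at least $(1-2\rho)V$ elements, and $\cN'\cN'\subseteq H$. So the group generated by $\cN'$ has a subgroup of index at most two inside $H$, and it is virtually cyclic. The hypothesis gives $\rho\ge1/T$.

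Let $j=\max(1,\lfloor1/(2\rho)\rfloor)$, so that $2j\le T$. The chain $\bar P^2$ leaves $H$ with probability $\rho$ at each step. By symmetry, it enters $H$ from any other coset with probability at most $\rho$. Considering the paths that leave once and do not return, we get
\[
1-\bar P^{2j}(H,H)\ge j\rho(1-\rho)^{j-1}\ge1/8.
\]
Finally, $\bar P^{2j}(H,H)$ is nonincreasing in $j$, because $\bar P$ is a symmetric contraction.
\end{proof}

The next lemma uses the packing argument of Benjamini, Finucane and Tessera \cite{BFT17}.

\begin{lemma}\label{l:growth}
Let $S\ni o$ be a finite symmetric set that generates a group which is not virtually cyclic. Then $|S^{3r+1}|\ge4|S^r|$ for all $r\ge1$.
\end{lemma}

\begin{proof}
The Cayley graph defined by $S$ is infinite, so it contains a bi-infinite geodesic $(x_i)_{i\in\Z}$. If all vertices were within a bounded distance of it, the group would be two-ended and hence virtually cyclic \cite[Theorem I.8.32]{BH99}. So there is a vertex $y$ at distance exactly $2r+1$ from the geodesic, and we may assume that $x_0$ is a nearest point. The balls of radius $r$ around $y$, $x_0$, $x_{2r+1}$ and $x_{-2r-1}$ are disjoint, and they lie in the ball of radius $3r+1$ around $x_0$.
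\end{proof}

\begin{proof}[Proof of Proposition \ref{p:iso}]
We adapt the argument of Coulhon and Saloff-Coste \cite{CSC93}. Let $W$ be finite with $|W|\ge T^3$, and put $f(x)=|Wx\setminus W|$. Then $f(x^{-1})=f(x)$ and $f(xy)\le f(x)+f(y)$, and
\[
\partial:=P^T(W,W^c)=\sum_x\nu(x)f(x).
\]
Let $S=\{o\}\cup\{x:\nu(x)>0,\ f(x)\le16\partial\}$. By Markov's inequality, $\nu(S)\ge15/16$. Hence $|S|\ge15/(16q_T)\ge T^3$, and by Lemma \ref{l:escape} the group generated by $S$ is not virtually cyclic.

Define $r_0=1$ and $r_{k+1}=3r_k+1$, so that $r_k\le2\cdot3^k$. Lemma \ref{l:growth} gives $|S^{r_k}|\ge4^kT^3$. Take the least $k$ with $4^kT^3\ge2|W|$; then $4^k\le8|W|/T^3$. Since $\sum_x|Wx\cap W|=|W|^2$, some $x\in S^{r_k}$ has $f(x)\ge|W|/2$. By subadditivity, $|W|/2\le16\partial\,r_k$. As $3\le4^{4/5}$, we conclude that
\[
\partial\ge\frac{|W|}{64\cdot3^k}\ge\frac{|W|}{64}\Big(\frac{8|W|}{T^3}\Big)^{-4/5}\ge\frac{T^3}{400}\Big(\frac{|W|}{T^3}\Big)^{1/5}.\qedhere
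\]
\end{proof}

\end{document}
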